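\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The finite simple quotients of the modular group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a nondegenerate quadratic space of even dimension $n\geq 8$ over a finite field. We prove that every isometry of $V$ with $n$ distinct eigenvalues, none equal to $\pm1$, is the product of an involution and an element of order three. As a consequence, $\Omega_n^{\pm}(q)$ is $(2,3)$-generated for every even $n\geq10$ and every $q$. These groups include all the cases left open by earlier work, so the classification of the finite simple quotients of $PSL_2(\Z)$ is complete.
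\end{abstract}

\maketitle

\section{Introduction and statement of results}

Many questions about a simple group ask whether it has generators of a prescribed kind. For algebraic groups there are now precise answers. Gerhardt \cite{Ger} determined which tuples of conjugacy classes of $SL_n(k)$ contain generators of a Zariski dense subgroup, and Burness, Gerhardt and Guralnick \cite{BGG} treated classes of prime order in the symplectic and orthogonal groups. These theorems imply that finite groups of Lie type are generated by elements of given prime orders, with few exceptions, once the field is large. They give no information about any particular small field.

The oldest problem of this kind, and one of the motivating questions in \cite{Ger}, is to decide which finite simple groups are quotients of the modular group $PSL_2(\Z)\cong C_2\ast C_3$. Equivalently, one asks which of them are \emph{$(2,3)$-generated}, that is, generated by an involution and an element of order three. Miller \cite{Mil} settled the alternating groups in 1901, Woldar \cite{Wol} the sporadic groups, and L\"ubeck and Malle \cite{LM} the exceptional groups of Lie type. Explicit generators for many classical groups of large rank were found by Tamburini, Wilson and Gavioli \cite{TWG,TW}. Liebeck and Shalev \cite{LS} proved that, apart from the groups $PSp_4(2^f)$ and $PSp_4(3^f)$, only finitely many simple classical groups fail to be $(2,3)$-generated. Their argument does not identify the exceptions, and finding them is a problem in the Kourovka Notebook \cite[Problem 18.98]{Kou}.

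Work of many authors, completed by Pellegrini and Tamburini, has dealt with the linear, unitary and symplectic groups, and with the orthogonal groups of odd dimension or dimension eight \cite{P67,Plin,PTu,PTs,PT8,PTo}. What remains is the family $P\Omega^{\pm}_n(q)$ with $n\geq10$ even. The best previous result we know for these groups in small rank is in \cite{PTo}. It covers $\Omega^+_{4j}(q)$ for $j\geq3$ and $q$ odd, and $\Omega^{\pm}_{4j+2}(q)$ for $j\geq4$ and $q\equiv\pm1\pmod 4$. In this paper we settle the whole family, and obtain the following classification.

\begin{theorem}\label{classification}
A finite nonabelian simple group is a quotient of $PSL_2(\Z)$ if and only if it is isomorphic to none of the following groups:
\begin{itemize}
\item[$(i)$] ${}^2B_2(2^{2f+1})$ $(f\geq1)$, $PSp_4(2^f)$ $(f\geq2)$, $PSp_4(3^f)$ $(f\geq1)$;
\item[$(ii)$] $\Alt_6$, $\Alt_7$, $\Alt_8$;
\item[$(iii)$] $PSL_3(4)$, $PSU_3(3)$, $PSU_3(5)$, $PSU_4(3)$, $PSU_5(2)$, $\Omega_8^+(2)$, $P\Omega_8^+(3)$;
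\item[$(iv)$] $M_{11}$, $M_{22}$, $M_{23}$, $McL$.
\end{itemize}
\end{theorem}

The groups in this list were already known to be exceptions. Our contribution is that there are no others, and this is the content of the next result.

\begin{theorem}\label{generation}
The groups $\Omega_n^+(q)$ and $\Omega_n^-(q)$ are $(2,3)$-generated for every even $n\geq10$ and every prime power $q$.
\end{theorem}

The proof uses no computer calculations and does not require $n$ or $q$ to be large. It is independent of \cite{PTo}, except for the groups $\Omega^+_{4j}(3)$, where we quote that paper. The main step is to show that the product of the two generators can be chosen almost freely. Call an isometry of an $n$-dimensional quadratic space \emph{separable} if it has $n$ distinct eigenvalues, none of them equal to $\pm1$.

\begin{theorem}\label{factor}
Let $V$ be a nondegenerate quadratic space of even dimension $n\geq8$ over a finite field. Then every separable element of $O(V)$ can be written as $xy$, where $x,y\in O(V)$ have orders $2$ and $3$.
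\end{theorem}

We now outline the argument. Given a separable element $z$, we find a vector $v$ such that $v,zv,\ldots,z^{d-1}v$ span a large totally singular subspace $W$. We look for $y$ in the stabilizer of $W$, and for $x$ in the stabilizer of the hyperplane $W\cap zW$. The actions of $x$ and $y$ on these two subspaces are fixed in advance and do not depend on $z$. The equation $z=xy$ then becomes an equation in a unipotent group of class two. It reduces to two systems of linear equations, which we show are solvable over every field. To deduce Theorem \ref{generation}, we choose $z$ to lie in few maximal subgroups, and use the action on $W$ to show that $\langle x,y\rangle$ lies in none of them.

Several ideas are borrowed. The subspace $W$ is modelled on Steinberg's cross-section of the regular classes \cite{St}, and on Lusztig's description of Bruhat cells in classical groups by orbits of vectors \cite{Lu}. The action on $W$ is built by joining small diagrams, in the manner of Higman and Conder \cite{Con}. Prescribing a product with few overgroups is the strategy of \cite{MSW} and \cite{LM}. The use of an element with a fixed space of codimension two, together with a theorem of Guralnick and Saxl \cite{GS}, follows Pellegrini and Tamburini. Theorem \ref{factor} is elementary, while Theorem \ref{generation} depends on the classification of finite simple groups through the results quoted in Section 4.

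\section{Preliminary results}

Throughout, $F=\F_q$ with $q=p^f$, and $k$ is an algebraic closure of $F$. We let $V$ be a vector space of dimension $n=2m$ over $F$, with a quadratic form $Q$ whose polar form $B$ is nondegenerate. The map $g\mapsto \rk(g-1)\bmod 2$ is a homomorphism on $O(V)$, called the \emph{Dickson invariant}. For odd $p$ it records the determinant. We refer to \cite{KL,Tay} for standard facts about orthogonal groups.

Let $W$ be a totally singular subspace and put $E=W^\perp/W$. Write $U(W)$ for the group of isometries acting trivially on $W$ and on $E$, and $Z(W)$ for the subgroup acting trivially on $W^\perp$. There are isomorphisms
\begin{equation}\label{radical}
Z(W)\cong \Lambda^2W,\qquad U(W)/Z(W)\cong W\otimes E,
\end{equation}
equivariant for the stabilizer of $W$. Under the first, $w\wedge w'$ corresponds to the map $u\mapsto u+B(u,w')w-B(u,w)w'$. An isometry stabilizing $W$ has the same Dickson invariant as the isometry it induces on $E$.

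Let $z\in O(V)$ be separable and put $A=F[z]$. Taking adjoints gives an involution $w\mapsto\bar w$ of $A$ with $\bar z=z^{-1}$. Its fixed algebra is $A^+=F[z+z^{-1}]$, of dimension $m$. Let $\Tr:A^+\to F$ be the trace. The first assertion below is well known.

\begin{lemma}\label{model}
The $A$-module $V$ can be identified with $A$ in such a way that $Q(w)=\Tr(w\bar w)$. Moreover the map
$$v\mapsto \big(Q(v),\,B(zv,v),\ldots,B(z^{m-1}v,v)\big)$$
from $V$ to $F^m$ is surjective.
\end{lemma}

\begin{proof}
The algebra $A^+$ is a product of finite fields, and $A$ is an \'etale quadratic extension of it. Hence the norm $w\mapsto w\bar w$ maps $A$ onto $A^+$. Since $z$ has distinct eigenvalues, $V$ is free of rank one over $A$. We then have $B(w,w')=\Tr_{A/F}(\alpha w\bar w')$ for a unit $\alpha$, which lies in $A^+$ because $B$ is symmetric. After changing the generator we may assume $\alpha=1$. Now $Q(w)-\Tr(w\bar w)$ is a $z$-invariant quadratic form with zero polar form. For odd $p$ it is zero. For $p=2$ it is the square of a $z$-invariant linear functional, and so is zero because $z-1$ is invertible.

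Finally, $B(z^jv,v)=\Tr((z^j+z^{-j})v\bar v)$. The elements $1$ and $z^j+z^{-j}$, for $1\leq j<m$, form a basis of $A^+$. Surjectivity follows, since the trace form is nondegenerate and the norm is surjective.
\end{proof}

Next we describe the action that our generators will have on a totally singular subspace. A \emph{partial module} consists of a vector space $W$ over $F$, a hyperplane $W^0$, and elements $X\in GL(W^0)$ and $Y\in GL(W)$ with $X^2=1$ and $Y^3=1$. A form on $W$ is \emph{invariant} if $Y$ preserves it and $X$ preserves its restriction to $W^0$. A \emph{character} is a nonzero $F$-linear map $\varphi:W\to k$ such that $\varphi Y=\eta\varphi$ on $W$ and $\varphi X=\epsilon\varphi$ on $W^0$, for some scalars with $\eta^3=\epsilon^2=1$. We also put
$$L_X=\{\omega\in\Lambda^2W^0 : X\omega=-\omega\},\qquad L_Y=(1-Y)\Lambda^2W.$$

We define a partial module $W_d$ of each dimension $d\geq1$. Let $\delta=1$ if $p=2$, and $\delta=0$ otherwise. In each case the hyperplane $W_d^0$ is spanned by all the basis vectors other than $a_d$.

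\begin{itemize}
\item[-] $W_1=\langle a_1\rangle$, with $Y=1$.
\item[-] $W_2=\langle a_2,c_2\rangle$, with $Yc_2=a_2$, $Ya_2=-a_2-c_2$ and $Xc_2=c_2$.
\item[-] $W_3=\langle a_3,b_3,c_3\rangle$, with $Y:a_3\mapsto b_3\mapsto c_3\mapsto a_3$, $Xb_3=b_3$ and $Xc_3=-c_3+\delta b_3$.
\item[-] For $d\geq4$, $W_d=W_{d-3}\oplus\langle a_d,b_d,c_d\rangle$. The maps $X$ and $Y$ extend those of $W_{d-3}$. We let $Y:a_d\mapsto b_d\mapsto c_d\mapsto a_d$, we let $X$ interchange $a_{d-3}$ and $b_d$, and we set
$$Xc_4=c_4,\qquad Xc_5=-c_5+\delta c_2,\qquad Xc_7=-c_7+\delta c_4,$$
and $Xc_d=-c_d$ for all other $d\geq4$.
\end{itemize}

\begin{proposition}\label{partial}
Let $W=W_d$, where $d=3$ or $d\geq5$.
\begin{itemize}
\item[$(i)$] There is a basis $w_0,\ldots,w_{d-1}$ of $W$ such that $Yw_j\in W^0$ and $XYw_j=w_{j+1}$ for $0\leq j\leq d-2$.
\item[$(ii)$] $W$ has no characters.
\item[$(iii)$] $\Lambda^2W=L_X+L_Y$.
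\item[$(iv)$] If $d\geq6$, then $L_X\cap L_Y\neq0$.
\item[$(v)$] If $d\equiv2\pmod3$, the invariant quadratic forms on $W$ make up a space of dimension at most one.
\end{itemize}
\end{proposition}

\begin{proof}
$(i)$ The map $\theta=XY$ is defined on the hyperplane $Y^{-1}W^0$ and is injective. We claim that for every $d\geq1$ it has no eigenvector over $k$. An eigenvector $w$ would lie in $W^0\cap Y^{-1}W^0$. For $d\leq2$ this intersection is zero. For $d=3$ it is $\langle b_3\rangle$, and $\theta b_3\notin\langle b_3\rangle$. For $d\geq4$ it is $W_{d-3}\oplus\langle b_d\rangle$. In this case the coefficient of $c_d$ in $\theta w$ is, up to sign, the coefficient of $b_d$ in $w$. Hence $w\in W_{d-3}$. The coefficient of $b_d$ in $\theta w$ is now the coefficient of $a_{d-3}$ in $Yw$, so this vanishes too. Thus $w$ is an eigenvector for $W_{d-3}$, and the claim follows by induction.

The domain of $\theta^{d-1}$ has codimension at most $d-1$, so it contains some $w_0\neq0$. Put $w_j=\theta^jw_0$. A linear dependence among $w_0,\ldots,w_{d-1}$ would give a nonzero $\theta$-stable subspace of the domain of $\theta$, contrary to the claim.

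$(ii)$ Any two of the defining basis vectors are connected by a sequence of relations of the form $Yu=u'$ or $Xu=u'$. So a character $\varphi$ is nonzero on all of them. One of the pairs $(b_3,c_3)$, $(c_2,c_5)$, $(c_4,c_7)$ lies in $W^0$, and this pair $(u,u')$ satisfies $Xu=u$ and $Xu'=-u'+\delta u$. The first equation gives $\epsilon=1$. The second then gives $2\varphi(u')=\delta\varphi(u)$, which is false in every characteristic.

$(iii)$ Let $\beta$ be an alternating form on $W_d$ which annihilates $L_X$ and $L_Y$. Since $L_X$ contains $(1-X)\Lambda^2W^0$, the form $\beta$ is invariant. We show by induction that $\beta=0$ for every $d\neq2$. This is clear for $d=1$. For $d=3$ it holds because $b_3\wedge c_3\in L_X$.

For $d\geq4$ we first show that
\begin{equation}\label{step}
\beta(W_{d-3},W_{d-3})=0\quad\text{and}\quad \beta(W_{d-3},b_d)=0 .
\end{equation}
Note that $\beta(a_{d-3},b_d)=0$, since $a_{d-3}\wedge b_d\in L_X$. If $d\neq5$, the first equation in \eqref{step} holds by induction. For $w\in W_{d-3}^0$ we then have $\beta(w,b_d)=\beta(Xw,a_{d-3})=0$, which gives the second. If $d=5$, then $c_2\wedge c_5\in L_X$, and so
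$$0=\beta(c_2,c_5)=\beta(Y^{-1}c_2,b_5)=-\beta(a_2+c_2,b_5).$$
Hence $\beta(c_2,b_5)=0$, and applying $X$ gives $\beta(c_2,a_2)=0$. This proves \eqref{step}.

Applying $Y$ to \eqref{step}, we see that $W_{d-3}$ is orthogonal to $a_d$, $b_d$ and $c_d$. Finally $\beta(b_d,c_d)=\beta(a_{d-3},Xc_d)=0$, and applying $Y$ again shows that $\beta=0$.

$(iv)$ The spaces $L_X$ and $L_Y$ for $W_d$ contain those for $W_{d-3}$, so it is enough to treat $d=6,7,8$. In these cases $\Lambda^2W$ is a free $\langle Y\rangle$-module, apart from one trivial summand when $d=8$. Thus $\dim L_Y=10,14,18$ respectively. As an $\langle X\rangle$-module, $W^0$ is the sum of two regular modules and a line, of three regular modules, or of three regular modules and a line. Thus $\dim L_X=6,9,12$. The totals $16,23,30$ exceed $\dim\Lambda^2W=15,21,28$.

$(v)$ Let $\kappa$ be an invariant quadratic form with $\kappa(a_2)=0$, and let $\beta$ be its polar form. It suffices to show that $\kappa=0$. The vectors $c_2$, $a_2$, $-a_2-c_2$ form a $Y$-orbit, so $\kappa$ vanishes on $W_2$. Suppose inductively that $\kappa$ vanishes on $W_{d-3}$. As in $(iii)$, we get $\beta(W_{d-3}^0,b_d)=0$. We claim that $\beta(a_{d-3},b_d)=0$ as well.

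If $d=5$, then $\beta(c_2,c_5)=0$. For odd $p$ this follows from $Xc_2=c_2$ and $Xc_5=-c_5$, and for $p=2$ from $\kappa(c_5+c_2)=\kappa(c_5)$. Since $\beta(c_2,c_5)=-\beta(a_2+c_2,b_5)$, the claim follows. If $d\geq8$, applying $Y$, $X$ and $Y^{-1}$ in turn gives
$$\beta(a_{d-3},b_d)=\beta(b_{d-3},c_d)=-\beta(a_{d-6},c_d)=-\beta(Y^{-1}a_{d-6},b_d).$$
This is zero because $W_{d-6}\subseteq W^0_{d-3}$.

So \eqref{step} holds, and $\beta=0$ as in $(iii)$. Finally $\kappa(b_d)=\kappa(a_{d-3})=0$, so $\kappa$ vanishes on $a_d$, $b_d$ and $c_d$. Hence $\kappa=0$.
\end{proof}

\section{Proof of Theorem \ref{factor}}

In this section $n\geq8$ and $z\in O(V)$ is separable. Put $\chi(t)=\det(1-tz)$, and let
$$(d,\psi(t))=\begin{cases}(m-1,\ 1-t^2)&\text{if }n\neq10,\\ (3,\ (1-t^2)(1+t+t^2))&\text{if }n=10.\end{cases}$$
Thus $d=3$ or $d\geq5$, and $\psi$ is a divisor of $1-t^6$ of degree $n-2d$.

For $v\in V$ write $\gamma_j=B(z^jv,v)$, so that $\gamma_{-j}=\gamma_j$, and put $\Gamma(t)=\sum_{j\geq1}\gamma_jt^j$. By Lemma \ref{model} we can choose $v$ with
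\begin{equation}\label{chain}
Q(v)=0,\qquad \gamma_1=\cdots=\gamma_{d-1}=0,\qquad\gamma_d=1 .
\end{equation}
When $n=10$ we may also prescribe $\gamma_4$, and we do this so that $\chi(t)(1+\gamma_4t)\equiv1+t\pmod{t^2}$. Define
$$W=\langle v,zv,\ldots,z^{d-1}v\rangle,\qquad W^0=\langle zv,\ldots,z^{d-1}v\rangle .$$
By \eqref{chain}, $W$ is totally singular. It has dimension $d$, since a relation with highest term $z^iv$, where $i<d$, leads to a contradiction on applying $z^{d-i}$ and pairing with $v$.

The space $W+zW$ is the orthogonal sum of its radical $W^0$ and the hyperbolic plane $\langle v,z^dv\rangle$. Therefore $E=(W+zW)^\perp/W^0$ maps isomorphically onto both $W^\perp/W$ and $(zW)^\perp/zW$. Since $z$ carries the first of these to the second, it induces an isometry $\sigma$ of $E$.

\begin{lemma}\label{sigma}
We have $\det(1-t\sigma)=t^{-d}\chi(t)\Gamma(t)=\psi(t)$. In particular $\sigma^6=1$. If $n\neq10$, then $\sigma$ is a reflection.
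\end{lemma}

\begin{proof}
Put $s=z^dv-v$, so that $Q(s)=-1$, and let $\rho$ be the reflection in $s$. It interchanges $v$ and $z^dv$, and fixes $(W+zW)^\perp$ pointwise. Hence $\rho z$ permutes the given basis of $W$ cyclically and induces $\sigma$ on $W^\perp/W$. It follows that
$$\det(1-t\rho z)=(1-t^d)^2\det(1-t\sigma).$$
On the other hand $\rho z-z$ has rank one, and $B(z^js,s)=2\gamma_j-\gamma_{j+d}-\gamma_{j-d}$. Using \eqref{chain} we find
\begin{align*}
\det(1-t\rho z)&=\chi(t)\Big(1-\sum_{j\geq1}B(z^js,s)t^j\Big)\\
&=\chi(t)\big(1-2\Gamma+(t^{-d}\Gamma-1)+t^d\Gamma\big)=t^{-d}(1-t^d)^2\chi(t)\Gamma(t).
\end{align*}
This proves the first equality.

As $\rk(z-1)=n$ is even, $\rho z$ has Dickson invariant $1$, and hence so does $\sigma$. If $n\neq10$, then $\dim E=2$, so $\sigma$ is a reflection and $\det(1-t\sigma)=1-t^2$. Suppose $n=10$, so $\dim E=4$. The eigenvalues of $\sigma$ other than $\pm1$ occur in inverse pairs. For odd $p$, both $1$ and $-1$ have odd multiplicity. For $p=2$, the eigenvalue $1$ occurs and has even multiplicity. In either case $\det(1-t\sigma)=(1-t^2)(1+\lambda t+t^2)$ for some $\lambda$, and the choice of $\gamma_4$ gives $\lambda=1$.
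\end{proof}

By Proposition \ref{partial}$(i)$, we may identify $W$ with the partial module $W_d$ through $w_j\mapsto z^jv$. The two hyperplanes called $W^0$ then coincide, and
\begin{equation}\label{agree}
zY^{-1}w=Xw\qquad\text{for all }w\in W^0 .
\end{equation}
The next result is a more precise form of Theorem \ref{factor}. We write $Y^*$ for the contragredient of $Y$.

\begin{proposition}\label{main}
There are elements $x,y\in O(V)$ of orders $2$ and $3$ such that $z=xy$ and the following hold.
\begin{itemize}
\item[$(i)$] The element $y$ preserves $W$ and acts on it as $Y$. As a linear map, $y$ is conjugate to $Y\oplus Y^*\oplus\sigma^4$.
\item[$(ii)$] The element $x$ preserves $W^0$ and acts on it as $X$. On $(W^0)^\perp/W^0$ it acts as the direct sum of $\sigma^3$ and a reflection of a hyperbolic plane. Also $B(v,xv)\neq0$.
\end{itemize}
If $d\geq6$, there are two such factorizations $z=xy=x'y'$ for which $x^{-1}x'$ is a nontrivial element of $Z(W)$.
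\end{proposition}

\begin{proof}
Put $v'=zY^{-1}v$. By \eqref{agree}, $v'$ lies in $zW$ but not in $W^0$. So $\Pi=\langle v,v'\rangle$ is a hyperbolic plane orthogonal to $W^0$. Choose a totally singular subspace $W'\subseteq\Pi^\perp$ dual to $W^0$, and identify $E$ with the orthogonal complement of $\Pi+W^0+W'$. Then
$$V=\Pi\perp(W^0\oplus W')\perp E .$$

Let $x_0$ interchange $v$ and $v'$, and act as $X$ on $W^0$, as the contragredient of $X$ on $W'$, and as $\sigma^3$ on $E$. Let $y_0$ act as $Y$ on $W$, as $Y^*$ on the dual space $W'\oplus\langle v'\rangle$, and as $\sigma^4$ on $E$. By Lemma \ref{sigma}, these are isometries of orders $2$ and $3$. By \eqref{agree}, $x_0$ agrees with $zY^{-1}$ on $W$. Since also $\sigma^3\sigma^4=\sigma$, we have
$$z=x_0uy_0\quad\text{for some }u\in U(W).$$
It remains to absorb $u$ into the two factors.

Let $U_0$ be the group $U(W^0)$ formed inside $O(\Pi^\perp)$, acting trivially on $\Pi$. It is a subgroup of $U(W)$ normalized by $x_0$. In terms of \eqref{radical}, it contains $\Lambda^2W^0$ and has image $W^0\otimes E$ in $W\otimes E$. We claim that
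\begin{equation}\label{linear}
W\otimes E=(1-X\otimes\sigma^3)(W^0\otimes E)+(1-Y\otimes\sigma^4)(W\otimes E).
\end{equation}
A linear functional vanishing on the right side is the same as a linear map $\varphi:W\to E^*$ which intertwines $X$ with $\sigma^3$ and $Y$ with $\sigma^4$. Suppose $\varphi\neq0$. Choose a $\sigma$-stable full flag in $E^*\otimes k$, and take its smallest member containing $\varphi(W)$. Composing $\varphi$ with the projection onto the top quotient of this member gives a character of $W$. This contradicts Proposition \ref{partial}$(ii)$, and proves \eqref{linear}.

For $g\in U_0$ and $h\in U(W)$, put
$$x_1=g^{-1}x_0g=x_0u_g,\qquad y_1=hy_0h^{-1}=u_hy_0 .$$
Then $u_g\in U_0$ and $u_h\in U(W)$. As $g$ and $h$ vary, their images in $W\otimes E$ run through the two summands in \eqref{linear}. So we can choose $g$ and $h$ with $u\equiv u_gu_h$ modulo $Z(W)$. This gives
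$$z=x_1u'y_1\quad\text{for some }u'\in Z(W)=\Lambda^2W .$$

By Proposition \ref{partial}$(iii)$, write $u'=u_1u_2$ with $u_1\in L_X$ and $u_2\in L_Y$. Put $x=x_1u_1$ and $y=u_2y_1$, so that $z=xy$. Since $x_1$ acts on $W^0$ as $X$, it inverts $u_1$, and therefore $x^2=1$. Since $y_1$ acts on $W$ as $Y$ and $u_2\in(1-Y)\Lambda^2W$, the element $y$ is conjugate to $y_1$ under $Z(W)$. Thus $y$ is conjugate to $y_0$ under $U(W)$, which proves $(i)$. We also have $x\in x_0U_0$, and $U_0$ acts trivially on $W$ and on $(W^0)^\perp/W^0$. This proves $(ii)$, as $xv=v'$.

If $d\geq6$, Proposition \ref{partial}$(iv)$ gives a second decomposition of $u'$, and hence a second factorization.
\end{proof}

\section{Proof of Theorem \ref{generation}}

Now let $n\geq10$ and $G=\Omega(V)=\Omega^{\pm}_n(q)$. The groups $\Omega^+_{4j}(3)$ with $j\geq3$ are $(2,3)$-generated by \cite{PTo}. In every other case we choose a separable element $z\in G$ as follows.

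\begin{itemize}
\item[(A)] If $V$ has minus type, $z$ is irreducible of order $(q^m+1)/(2,q-1)$.
\item[(B)] If $V$ has plus type, $m$ is odd and $(n,q)\neq(10,2)$, write $V=V_1\perp V_2$ with $V_1$ and $V_2$ of minus type and $\dim V_2=2$. Let $z=z_1\perp z_2$, where $z_1$ and $z_2$ are irreducible of orders $q^{m-1}+1$ and $q+1$.
\item[(C)] If $V$ has plus type, $m$ is even and $q\neq3$, decompose $V$ and $z$ as in (B). This time the order of $z_1$ is the largest divisor of $q^{m-1}+1$ prime to $q+1$, and the order of $z_2$ is $(q+1)/(2,q-1)$.
\item[(D)] If $G=\Omega_{10}^+(2)$, $z$ is an element of order $31$ in a subgroup $GL_5(2)$ preserving two complementary totally singular $5$-spaces.
\end{itemize}

In case (B) with $q$ odd, both $z_1$ and $z_2$ have nontrivial spinor norm, so $z\in G$. In case (C), $z_1$ is irreducible because its order is divisible by a primitive prime divisor of $q^{n-2}-1$, and $z_2$ is irreducible because its order is at least $3$.

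Let $v$, $W$, $x$ and $y$ be as in Section 3, and put $H=\langle x,y\rangle$. Since $y$ has odd order and $z\in G$, we have $H\leq G$. We will show that $H=G$, after making a suitable choice of factorization in case (A). Note that the centralizer of $z$ in $\End(V)$ is $A=F[z]$.

\begin{lemma}\label{quadratic}
Assume case {\rm (A)}, {\rm (B)} or {\rm (C)}, and let $K\subseteq A$ be a quadratic field extension of $F$.
\begin{itemize}
\item[$(i)$] $W\cap\lambda W=0$ for every $\lambda\in K\setminus F$.
\item[$(ii)$] If $\lambda\mapsto\bar\lambda$ restricts to a nontrivial automorphism of $K$, then $H$ does not centralize $K$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ Put $V_1=V$ in case (A). In all cases $v$ has a nonzero component in $V_1$, because $\dim W>2$. The restriction of $z$ to $V_1$ has degree at least $m-1\geq d$ over $K$. Suppose $\lambda P(z)v=R(z)v$, where $P,R\in F[t]$ have degree less than $d$. Then $\lambda P-R\in K[t]$ annihilates $z$ on $V_1$, and so is the zero polynomial. Hence $P=R=0$.

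$(ii)$ Suppose $H$ centralizes $K$. If $p=2$, choose $\lambda\in K$ with $\lambda+\bar\lambda=1$. Then $B(\bar\lambda v,xv)=B(v,x\lambda v)=B(xv,\lambda v)$. Hence $B(v,xv)=2B(\lambda v,xv)=0$, contrary to Proposition \ref{main}$(ii)$.

If $p$ is odd, choose $\lambda\neq0$ with $\bar\lambda=-\lambda$. Then $B(\lambda w,w')$ is an $H$-invariant alternating form. Its restriction to $W$ is invariant, so it annihilates $L_Y$ and $L_X=(1-X)\Lambda^2W^0$. By Proposition \ref{partial}$(iii)$ this restriction is zero. As $\lambda\bar\lambda\in F$, it follows that $W+\lambda W$ is totally isotropic. But by $(i)$ this space has dimension $2d>m$.
\end{proof}

For the groups of minus type we use the following special case of the main theorem of Bereczky \cite{Ber}; see also \cite[Theorem 1.1]{MSW}.

\begin{theorem}\label{singer}
Let $n\geq10$, and let $z\in\Omega_n^-(q)$ be irreducible of order $(q^m+1)/(2,q-1)$. Then every proper subgroup of $\Omega^-_n(q)$ containing $z$ normalizes a field $K\subseteq\End(V)$ of prime degree over $F$.
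\end{theorem}

\begin{proposition}\label{minus}
In case {\rm (A)}, the factorization $z=xy$ can be chosen so that $H=G$.
\end{proposition}

\begin{proof}
Here $A$ is a field of degree $n$ over $F$. Let $K_2$ be its quadratic subfield. If $d\geq6$, consider the two factorizations in Proposition \ref{main}. If $x$ and $x'$ both centralized $K_2$, the image of $x^{-1}x'-1$ would be a nonzero $K_2$-subspace of $W$, contrary to Lemma \ref{quadratic}$(i)$. So when $d\geq6$ we may assume that $x$ does not centralize $K_2$.

Suppose $H\neq G$. By Theorem \ref{singer}, $H$ normalizes a field $K$ of prime degree $\ell$ over $F$, and $\ell$ divides $n$. By Zsigmondy's theorem, some power $z_0$ of $z$ has order a primitive prime divisor of $q^n-1$. This prime exceeds $n$, so $z_0$ centralizes $K$. As $z_0$ is irreducible, $K\subseteq F[z_0]=A$, and so $z$ centralizes $K$. Then $x$ and $y$ induce mutually inverse automorphisms of $K$, of orders dividing $2$ and $3$. Hence $H$ centralizes $K$.

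By Lemma \ref{quadratic}$(ii)$ we have $K\subseteq A^+$, so $\ell$ divides $m$. With the identification of Lemma \ref{model}, put $Q_\mu(w)=\Tr(\mu w\bar w)$ for $\mu\in K$. These quadratic forms are $H$-invariant. Indeed $2Q_\mu(w)=B(\mu w,w)$ for odd $p$, while for $p=2$ we have $Q_\mu(w)=Q(\nu w)$, where $\nu\in K$ and $\nu^2=\mu$.

First assume $\ell=2$. Then $m$ is even, and our choice of $x$ forces $d=5$ and $n=12$. On $W_5^0$ the map $X-1$ has rank $2$. By Proposition \ref{main}$(ii)$ and Lemma \ref{sigma}, $x-1$ therefore has rank $2$ on each of $W^0$, $(W^0)^\perp/W^0$ and $V/(W^0)^\perp$. It follows that $\rk(x-1)=6$. (For odd $p$, $x$ is semisimple. For $p=2$, the rank is at least $6$, and it is at most $6$ since $(x-1)^2=0$.) Now $H$ preserves the nondegenerate $K$-valued quadratic form $\Tr_{A^+/K}(w\bar w)$ on the $6$-dimensional $K$-space $V$. For this form, $y$ and $z$ have Dickson invariant $0$. But $x-1$ has rank $3$ over $K$, which is a contradiction.

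Now assume $\ell$ is odd. The fixed space $V^y$ is a $K$-space, so $\ell$ divides $\dim V^y$. If $n=10$, then $\ell=5$. This is impossible, because $\dim V^y$ is even and $0<\dim V^y<10$. So $d=m-1$, and $\dim V^y=2\dim W^Y+2$ by Proposition \ref{main}$(i)$. If $d=3j$, then $\dim V^y=2j+2$ and $n=6j+2$. If $d=3j+1$, then $\dim V^y=2j+4$ and $n=6j+4$. In these two cases $3\dim V^y-n$ equals $4$ or $8$, and is not divisible by $\ell$.

This leaves $d\equiv2\pmod3$. Suppose $Q_\mu$ vanishes on $W$. Then $\mu v\bar v$ is orthogonal, under the trace form of $A^+$, to the $m-1$ independent elements $1$ and $z^j+z^{-j}$ with $1\leq j\leq m-2$. These conditions define a line, which is spanned by $v\bar v$. Hence $\mu\in F$. The restrictions of the forms $Q_\mu$ to $W$ therefore make up a space of invariant quadratic forms of dimension $\ell-1\geq2$. This contradicts Proposition \ref{partial}$(v)$.
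\end{proof}

We turn to cases (B) and (C). Let $r$ be a primitive prime divisor of $p^{f(n-2)}-1$. Then $r\equiv1\pmod{n-2}$, and $r$ divides the order of $z_1$ but does not divide $q+1$. Write $\overline V=V\otimes k$. The group $\langle z\rangle$ contains two useful elements.

\begin{itemize}
\item[-] An element $g$ of order $r$. It is trivial on $V_2$, and has $n-2$ distinct nontrivial eigenvalues on $\overline V_1$.
\item[-] An element $h$, of order dividing $q+1$, which is trivial on $V_1$ and has no nonzero fixed vector in $V_2$. In case (B) take $h=z^{q^{m-1}+1}=1\perp z_2^2$. In case (C) take $h=1\perp z_2$.
\end{itemize}

\begin{lemma}\label{irreducible}
In cases {\rm (B)} and {\rm (C)}, $H$ is irreducible and primitive on $\overline V$. It preserves no nontrivial tensor decomposition of $\overline V$, even up to a permutation of the factors.
\end{lemma}

\begin{proof}
The only proper nonzero $z$-invariant subspaces of $V$ are $V_1$ and $V_2$. So if $H$ is reducible on $V$, it preserves both. Then $y$ and $z$ induce elements of the cyclic rotation group of $V_2$, and so $H$ has an eigenbasis in $\overline V_2$. The corresponding coordinate functions vanish on $W$, since otherwise they would be characters. Hence $v\in V_1$, and $\det(1-tz_1)\Gamma(t)$ is a polynomial. By Lemma \ref{sigma}, $\det(1-tz_2)$ divides $\psi$. This forces $n=10$ and $z_2$ to have order $3$, so $q=2$, which has been excluded. Thus $H$ is irreducible on $V$.

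The centralizer of $H$ in $\End(V)$ is now a field $K\subseteq A=\F_{q^{n-2}}\times\F_{q^2}$, stable under taking adjoints. If $K\neq F$, it projects isomorphically onto the second factor, where the adjoint map is nontrivial. This contradicts Lemma \ref{quadratic}$(ii)$. So $H$ is irreducible on $\overline V$.

Suppose that $H$ permutes the summands of a nontrivial direct sum decomposition of $\overline V$. It does so transitively. If $g$ moves a summand, then since $r\geq n-1$ the summands are $n$ lines, and $g$ permutes $r=n-1$ of them cyclically. The element $h$ commutes with $g$ and has order prime to $r$. It therefore fixes each of these $n-1$ lines and acts on all of them by the same scalar. But $h$ has no eigenspace of dimension $n-1$ or more. So $g$ fixes every summand. A summand not contained in $\overline V_2$ then contains a one-dimensional eigenspace of $g$, and is consequently fixed by $z$. If $z$ fixes all the summands, then so do $x$ and $y$, as their orders are coprime. Otherwise $z$ acts as a transposition of two lines. In that case $H$ acts on $n\geq10$ lines through a quotient of $\langle x,y\mid x^2,y^3,(xy)^2\rangle\cong\Sym_3$. Neither action is transitive.

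For tensor decompositions we use the following observation. If $h=h_1\otimes h_2$ on $T_1\otimes T_2$ and $h_1$ is not scalar, then every eigenspace of the semisimple element $h$ has codimension at least $\dim T_2$.

Suppose first that $H$ preserves both factors of a decomposition $\overline V=T_1\otimes T_2$, where $2\leq\dim T_1\leq\dim T_2$. Then $\dim T_2\geq4$, so $h=1\otimes h_2$ and $\overline V_2=T_1\otimes(h_2-1)T_2$. As $g$ is trivial on this space, it acts as a scalar on $T_1$. Then $g$ has no simple eigenvalue, which is false.

The remaining possibility is that $H$ transitively permutes two or more factors, of dimension $e$ say. Then $n$ is an even perfect power, so $n\geq16$ and $n/e\geq4$. By the observation, $h$ must move some factor. Let $u$ act on this factor with distinct eigenvalues, and trivially on the others. The commutator $huh^{-1}u^{-1}$ acts factor by factor, and has distinct eigenvalues on one factor. So its fixed space has codimension at least $n/2\geq8$. However this codimension is at most $2\rk(h-1)=4$.
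\end{proof}

We can now apply the following consequence of \cite[Theorem 7.1]{GS}.

\begin{theorem}\label{bireflection}
Let $H\leq GL_n(k)$, with $n\geq10$, be finite, irreducible, primitive and tensor indecomposable. Suppose $\rk(h-1)=2$ for some $h\in H$. Then $H$ has an irreducible quasisimple normal subgroup $S$ such that one of the following holds:
\begin{itemize}
\item[$(i)$] $S$ is a classical group in characteristic $p$, acting on its natural module;
\item[$(ii)$] $S=\Alt_s$ with $s\in\{n+1,n+2\}$, acting on its fully deleted permutation module;
\item[$(iii)$] $n=10$, $p\neq2$ and $S\cong PSU_5(2)$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{plus}
In cases {\rm (B)} and {\rm (C)} we have $H=G$.
\end{proposition}

\begin{proof}
By Lemma \ref{irreducible}, Theorem \ref{bireflection} applies to $H$. Alternative $(iii)$ does not occur, since $r\equiv1\pmod 8$ while the primes dividing $|\mathrm{Aut}(PSU_5(2))|$ are $2$, $3$, $5$ and $11$.

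Suppose $(ii)$ holds. Then $H\leq\{\pm1\}\times\Sym_s$. Since $r\leq n+2$, we have $r=n-1$, and $g$ is an $r$-cycle. As $z$ centralizes $g$,
$$z\in\{\pm1\}\times\langle g\rangle\times\Sym_{s-r},\qquad s-r\leq3 .$$
In particular $z^{6r}=1$. In case (B) the number $q^{m-1}+1$ is prime to $3$, so it divides $2r=4m-2$. This is impossible, since $q^{m-1}+1>4m-2$ in that case.

In case (C), $h$ lies in $\{\pm1\}\times\Sym_{s-r}$ and has a fixed space of codimension two, so it is a $3$-cycle. Thus $s=n+2$, and $z_2$ has order $3$, so $q\in\{2,5\}$. Suppose $q=2$. Since $s\equiv2\pmod4$, the group $\Alt_s$ preserves no nonzero quadratic form on its fully deleted permutation module \cite[\S5.3]{KL}, a contradiction. Suppose $q=5$. The order of $z_1$ is prime to $6$, so it equals $r=2m-1$. But this order is at least $(5^{m-1}+1)/(6(m-1))$, which is larger.

Hence $(i)$ holds. As $S$ preserves $Q$, it is a group $\Omega_n^{\pm}(p^{f_0})$. Its traces lie in $F$, so $f_0$ divides $f$. The prime $r$ divides $|H|$ and $g$ is not scalar, so $r$ divides $|S|$. This gives $f(n-2)\leq f_0n$, whence $f_0=f$. Finally $|\Omega^-_n(q)|$ does not divide $|\Omega_n^+(q)|$, so $S=G$.
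\end{proof}

\begin{proof}[Proof of Theorem \ref{generation}]
By Propositions \ref{minus} and \ref{plus}, only case (D) remains. The maximal subgroups of $\Omega_{10}^+(2)$ of order divisible by $31$ are the stabilizers of totally singular $5$-spaces \cite{Atlas}. By Lemma \ref{sigma} and Proposition \ref{main}$(i)$, the characteristic polynomial of $y$ is $(t-1)^4(t^2+t+1)^3$. If $y$ preserved a totally singular $5$-space, the factor $t^2+t+1$ would have the same multiplicity on this space and on the quotient, which is its dual. Its total multiplicity would then be even. Hence $H$ lies in no maximal subgroup, and $H=G$.
\end{proof}

\section{The classification}

We finish by combining Theorem \ref{generation} with the known results for the other families.

\begin{proof}[Proof of Theorem \ref{classification}]
A nonabelian simple group is a quotient of $PSL_2(\Z)$ exactly when it is $(2,3)$-generated. Apart from the groups $P\Omega_n^{\pm}(q)$ with $n\geq10$ even, the simple groups which are not $(2,3)$-generated are precisely those in Table 1. The references \cite{Plin,PTu} include, or give the sources for, the linear and unitary groups of small dimension.

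\begin{center}
\small
\begin{tabular}{|p{3.5cm}|p{5.8cm}|p{1.8cm}|}
\hline
\multicolumn{3}{|c|}{Table 1: Simple groups which are not $(2,3)$-generated}\\
\hline
Family & Exceptions & Reference\\
\hline
alternating & $\Alt_6$, $\Alt_7$, $\Alt_8$ & \cite{Mil}\\
sporadic & $M_{11}$, $M_{22}$, $M_{23}$, $McL$ & \cite{Wol}\\
exceptional Lie type & ${}^2B_2(2^{2f+1})$, $G_2(2)'$ & \cite{LM}\\
linear & $PSL_2(9)$, $PSL_3(4)$, $PSL_4(2)$ & \cite{Plin}\\
unitary & $PSU_3(3)$, $PSU_3(5)$, $PSU_4(2)$, $PSU_4(3)$, $PSU_5(2)$ & \cite{PTu}\\
$PSp_4(q)$, $q\geq3$ & $q=2^f$ or $q=3^f$ & \cite{CD,LS}\\
$PSp_6(q)$, $\Omega_7(q)$ & none & \cite{P67}\\
$PSp_n(q)$, $n\geq8$ & none & \cite{PTs}\\
$\Omega_n(q)$, $n\geq9$ odd & none & \cite{PTo}\\
$P\Omega_8^{\pm}(q)$ & $\Omega_8^+(2)$, $P\Omega_8^+(3)$ & \cite{PT8,Vs}\\
\hline
\end{tabular}
\end{center}

By Theorem \ref{generation}, the remaining groups contribute no exceptions. The list in Theorem \ref{classification} now follows from the isomorphisms $PSL_2(9)\cong\Alt_6$, $PSL_4(2)\cong\Alt_8$, $PSU_4(2)\cong PSp_4(3)$ and $G_2(2)'\cong PSU_3(3)$.
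\end{proof}

As is well known, $(2,3)$-generation also yields generators lying in a single conjugacy class.

\begin{corollary}
Every finite nonabelian simple group not listed in Theorem \ref{classification} is generated by three conjugate involutions, which are permuted cyclically by an inner automorphism.
\end{corollary}

\begin{proof}
Let $x$ and $y$ be generators of orders $2$ and $3$. The subgroup generated by $x$, $x^y$ and $x^{y^2}$ is nontrivial and is normalized by $x$ and $y$, so it is the whole group.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ber} \'A. Bereczky, \emph{Maximal overgroups of Singer elements in classical groups}, J. Algebra \textbf{234} (2000), 187--206.

\bibitem{BGG} T. C. Burness, S. Gerhardt and R. M. Guralnick, \emph{Topological generation of simple algebraic groups}, arXiv:2108.06592.

\bibitem{CD} M. Cazzola and L. Di Martino, \emph{$(2,3)$-generation of $PSp(4,q)$, $q=p^n$, $p\neq2,3$}, Results Math. \textbf{23} (1993), 221--232.

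\bibitem{Con} M. D. E. Conder, \emph{Generators for alternating and symmetric groups}, J. London Math. Soc. \textbf{22} (1980), 75--86.

\bibitem{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, \emph{Atlas of finite groups}, Clarendon Press, Oxford, 1985.

\bibitem{Ger} S. Gerhardt, \emph{Topological generation of special linear groups}, arXiv preprint, 2018.

\bibitem{GS} R. M. Guralnick and J. Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003), 519--571.

\bibitem{Kou} E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory: the Kourovka Notebook}, no.~18, Novosibirsk, 2014.

\bibitem{KL} P. Kleidman and M. W. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge University Press, 1990.

\bibitem{LS} M. W. Liebeck and A. Shalev, \emph{Classical groups, probabilistic methods, and the $(2,3)$-generation problem}, Ann. of Math. \textbf{144} (1996), 77--125.

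\bibitem{LM} F. L\"ubeck and G. Malle, \emph{$(2,3)$-generation of exceptional groups}, J. London Math. Soc. \textbf{59} (1999), 109--122.

\bibitem{Lu} G. Lusztig, \emph{From conjugacy classes in the Weyl group to unipotent classes}, Represent. Theory \textbf{15} (2011), 494--530.

\bibitem{MSW} G. Malle, J. Saxl and T. Weigel, \emph{Generation of classical groups}, Geom. Dedicata \textbf{49} (1994), 85--116.

\bibitem{Mil} G. A. Miller, \emph{On the groups generated by two operators}, Bull. Amer. Math. Soc. \textbf{7} (1901), 424--426.

\bibitem{P67} M. A. Pellegrini, \emph{The $(2,3)$-generation of the classical simple groups of dimensions $6$ and $7$}, Bull. Aust. Math. Soc. \textbf{93} (2016), 61--72.

\bibitem{Plin} M. A. Pellegrini, \emph{The $(2,3)$-generation of the special linear groups over finite fields}, Bull. Aust. Math. Soc. \textbf{95} (2017), 48--53.

\bibitem{PTu} M. A. Pellegrini and M. C. Tamburini Bellani, \emph{The $(2,3)$-generation of the finite unitary groups}, J. Algebra \textbf{549} (2020), 319--345.

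\bibitem{PTs} M. A. Pellegrini and M. C. Tamburini Bellani, \emph{On the $(2,3)$-generation of the finite symplectic groups}, J. Algebra \textbf{598} (2022), 156--193.

\bibitem{PT8} M. A. Pellegrini and M. C. Tamburini Bellani, \emph{The $(2,3)$-generation of the finite $8$-dimensional orthogonal groups}, J. Group Theory \textbf{26} (2023), 333--356.

\bibitem{PTo} M. A. Pellegrini and M. C. Tamburini Bellani, \emph{The $(2,3)$-generation of the finite simple odd-dimensional orthogonal groups}, J. Aust. Math. Soc. \textbf{117} (2024), 130--148.

\bibitem{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES \textbf{25} (1965), 49--80.

\bibitem{TW} M. C. Tamburini and J. S. Wilson, \emph{On the $(2,3)$-generation of some classical groups, II}, J. Algebra \textbf{176} (1995), 667--680.

\bibitem{TWG} M. C. Tamburini, J. S. Wilson and N. Gavioli, \emph{On the $(2,3)$-generation of some classical groups, I}, J. Algebra \textbf{168} (1994), 353--370.

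\bibitem{Tay} D. E. Taylor, \emph{The geometry of the classical groups}, Heldermann, Berlin, 1992.

\bibitem{Vs} M. Vsemirnov, \emph{More classical groups which are not $(2,3)$-generated}, Arch. Math. \textbf{96} (2011), 123--129.

\bibitem{Wol} A. J. Woldar, \emph{On Hurwitz generation and genus actions of sporadic groups}, Illinois J. Math. \textbf{33} (1989), 416--437.

\end{thebibliography}

\end{document}
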